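# Kähler–Ricci flow through flips and expanding solitons

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. The flow through a singular time
3. Shrinking solitons and peak sections
4. Variation of Kähler potentials
5. Expanding solitons
6. Further directions

## 1. Introduction

In this paper, we show that the Kähler–Ricci flow on a projective manifold comes out of a flip or a divisorial contraction as an expanding soliton. This holds in every dimension, with no hypothesis of symmetry and none on the curvature.

More precisely, let $X$ be a projective manifold of dimension $n$, and let $\omega(t)$, $t\in[-T,0)$, solve $\partial_t\omega=-\mathrm{Ric}(\omega)$ with rational initial class. Assume that $t=0$ is a singular time and that the volume stays bounded away from zero. The limiting class defines a birational contraction $X\to Y$. Song and Tian [ST] continue the flow for $t>0$ on the relative canonical model $X^+\to Y$. For an extremal contraction, $X^+$ is either $Y$ or the flip, and it is usually singular.

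Fix $x\in X$ and $\lambda_j\to\infty$. Our main result (cf. Theorem 5.1) says that a subsequence of the flows $\lambda_j\omega(t/\lambda_j)$ converges smoothly near $x$, for all $t\in\mathbb R$ at once, on an open set which carries all of the volume. The limit satisfies
$$\omega+t\,\mathrm{Ric}(\omega)=\sqrt{-1}\,\partial\bar\partial v,\qquad \nabla^{1,0}v=V, \tag{1.1}$$
where $V$ is a holomorphic vector field independent of $t$. Thus it is a gradient shrinking soliton for $t<0$, a Kähler cone metric at $t=0$, and a **gradient expanding soliton for $t>0$**.

When $X^+$ is smooth we prove more (cf. Theorem 5.2). The scalar curvature satisfies $|R|\le C/t$, and the positive time slices converge in the pointed Gromov–Hausdorff sense to a complete expanding soliton with singularities of codimension at least four. When $X^+$ is singular, we do not prove Gromov–Hausdorff convergence at positive times.

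La Nave and Tian [LT] asked how the flow transforms under flips, and proposed to study this through metrics on a space having both sides of the flip as symplectic quotients. Transitions of the form (1.1) were constructed with symmetry by Feldman, Ilmanen and Knopf [FIK] and by Li [Li]. Song [So] conjectured that they model the birational surgeries of the flow; see [JST, §1] for the general formulation.

Much is now known for $t\le0$. Blow-ups are singular shrinking solitons [Ba2, HZ], the scalar curvature is of Type I [JS1], and the limit at the singular time is homeomorphic to $Y$ [JS2, LZ]. For $t>0$, the closest result we know is that of Chen, Hallgren and Lavoyer [CHL]. They establish the transition for a class of singularities which includes all noncollapsed ones on surfaces.

Self-similarity before the singular time comes from Perelman's entropy. After the singular time we use plurisubharmonicity instead. If $\varphi_t$ is a local potential of the flow, so is
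$$\varphi^a_t=a\,\varphi_{t/a}+nt\log a,\qquad a=e^{z+\bar z},\quad z\in\mathbb C. \tag{1.2}$$
On a shrinking soliton, (1.2) is jointly plurisubharmonic (psh) in the point and in $z$. We show that this property survives the surgery. Pulling (1.2) back by the flow of $V$ at time $-z$, we obtain a subharmonic function on $\mathbb C$ which is bounded above. It must be constant, and this is the soliton equation.

That smooth Kähler–Ricci flows preserve psh dependence on a parameter is due to Berman [Be]. On $X^+$ we use Bergman kernels, following Tsuji [Ts] and Cao, Guenancia and Păun [CGP]. Section 3 uses the method of Donaldson and Sun [DS], which has been applied to the flow in [HJST, HZ, JS2]. We claim no novelty for the partial $C^0$-estimate at negative times, and include it because we need a precise form.

## 2. The flow through a singular time

### 2.1. Flips and potentials

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\mathrm{tr}_\omega dd^c$, $|\nabla v|^2=g^{i\bar j}v_iv_{\bar j}$ and $\Box=\partial_t-\Delta$. The symbol $\nabla\nabla v$ denotes the $(2,0)$-part of the Hessian. A *weight* $\phi$ on a line bundle stands for the metric $e^{-\phi}$. In particular, the logarithm of a volume form is a weight on the canonical bundle $K$. A weight is *bounded* if it differs from a smooth one by a bounded function.

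We have $[\omega(t)]=2\pi c_1(L+tK_X)$ for a nef and big $\mathbb Q$-line bundle $L$. By the base point free theorem, $L$ is the pull-back of an ample bundle under a birational morphism $\pi:X\to Y$, and $-K_X$ is $\pi$-ample. The relative canonical model $X^+$ exists by [BCHM] and has canonical singularities. The negativity lemma gives $\pi_*\mathcal O(mK_X)=\mathcal O_Y(mK_Y)$, so $X^+\to Y$ is small.

Let $Y^\circ$ be the open set over which $\pi$ is an isomorphism. We regard it as a subset of $X$, $Y$ and $X^+$. Let $\theta$ be a weight on $L$ whose curvature $\omega_Y$ is a multiple of a Fubini–Study form on $Y$. Let $\kappa^-$ and $\kappa^+$ be smooth weights on $K_X$ and $K_{X^+}$. Local pluricanonical forms over $Y$ are holomorphic on $X$, so $\kappa^+\le\kappa^-+C$.

Choose a smooth blow-up $W$ of $Y$, along an ideal cosupported on $Y\setminus Y^\circ$, which dominates $X$ and $X^+$. Let $E$ be the divisor of this ideal. Its support is $W\setminus Y^\circ$, and it is exceptional over $X^+$. For a suitable metric on $E$ and some $\delta_0>0$, the function $\ell=-\log|s_E|^2_h$ is at least $1$, and $\omega_Y-\delta_0dd^c\ell$ extends to a Kähler form $\omega_W$ on $W$.

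The continued flow [ST, §§4–5] is given, for $|t|\le t_0$, by psh weights $\phi_t$ on $L+tK_X$ for $t\le0$ and on $L+tK_{X^+}$ for $t\ge0$. They are smooth on $Y^\circ\times[-t_0,t_0]$, where
$$\omega_t=dd^c\phi_t,\qquad \dot\phi_t=\log\omega_t^n,$$
and they satisfy
$$|\phi_t-\theta-t\kappa^\pm|\le C\quad(\pm t\ge0),\qquad e^{-C\ell}\omega_W\le\omega_t\le e^{C\ell}\omega_W. \tag{2.1}$$
The second estimate is the usual degenerate second order estimate, from which smoothness on $Y^\circ$ is deduced. For $t\ge0$ one applies it to the regularized flows on $W$ starting from $\omega_{-\epsilon}+\epsilon\omega_W$. The construction does not require $\pi$ to be extremal. We shrink $t_0$ whenever necessary.

Put
$$u=\phi-t\dot\phi+nt.$$
This is a weight on $L$ for every $t$, with $u_0=\phi_0$. Since $\ddot\phi=-R$,
$$dd^cu=\omega+t\,\mathrm{Ric},\qquad \dot u=n+tR=\Delta u. \tag{2.2}$$
If $v$ is the expression of $u$ in a local holomorphic frame, then
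$$\Box v=0,\qquad \Box|\nabla v|^2=-|\nabla\nabla v|^2-|\nabla\bar\nabla v|^2,\qquad \Box(t\Delta v)=|\nabla\bar\nabla v|^2. \tag{2.3}$$
The last identity follows from $\Box\Delta v=\langle \mathrm{Ric},dd^cv\rangle$ and (2.2). Consequently,
$$H:=t\Delta v+|\nabla v|^2-v\quad\text{satisfies}\quad \Box H=-|\nabla\nabla v|^2\le0. \tag{2.4}$$

By the flow *at scale $m$* we mean $m\phi_{t/m}+nt\log m$. It solves the same equations, with $L$ replaced by $mL$ and $u_t$ by $mu_{t/m}$.

### 2.2. Maximum principles

**Lemma 2.1.** *Let $\Omega\subset Y$ be open and $[t',t'']\subset[-t_0,t_0]$. Suppose that $w$ is smooth and bounded above on $(\overline\Omega\cap Y^\circ)\times[t',t'']$, and that $\Box w\le0$ where $w>0$. If $w\le0$ at $t=t'$ and on $\partial\Omega$, then $w\le0$.*

*Proof.* By (2.1), $|u-\theta|\le C+C|t|\ell$. Hence $b=\theta-\delta_0\ell-u$ satisfies $b\le C-\delta_0\ell/2$ if $t_0$ is small. Also $\Box b\le0$. Apply the usual maximum principle to $w+\epsilon(b-C-t+t')$ and let $\epsilon\to0$. ∎

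**Lemma 2.2.** *We have $R\ge-C$ and $|u-\theta|\le C$ on $Y^\circ\times[-t_0,t_0]$.*

*Proof.* By (2.1), $\phi_t=\theta+\min(t\kappa^+,t\kappa^-)+O(1)$. The minimum is concave in $t$, so
$$w=\tfrac12(\phi_{t+\epsilon}+\phi_{t-\epsilon})-\phi_t$$
is bounded above. Concavity of $\log\det$ gives $\Box w\le0$. At a fixed negative time, $w\le C\epsilon^2$. By Lemma 2.1 this persists, and so $\ddot\phi\le C$.

For $t\geq 0$, this semiconcavity and (2.1) give $\dot\phi_t-\kappa^+\ge-C$ and $t(\dot\phi_t-\kappa^+)\le C$. For $t\le0$ they give $\dot\phi_t-\kappa^-\le C$ and $|t|(\dot\phi_t-\kappa^-)\ge-C$. Hence $u-\theta$ is bounded. ∎

The next proof removes a singular set by a flux argument, an idea used for Kähler–Einstein currents in [C+].

**Lemma 2.3.** *We have $\omega_t\ge c\,\omega_Y$ on $Y^\circ\times[-t_0,t_0]$.*

*Proof.* Let $e=\mathrm{tr}_\omega\omega_Y$. The Schwarz lemma gives $\Box\log e\le Ae$, while $\Box(u-\theta)=e$. So $w=\log e-A(u-\theta)-C$ satisfies $\Box w\le0$. For large $C$, the maximum principle on $X$ gives $w\le0$ for $t\le0$. For $t\ge0$ we know that $w\le C\ell$.

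The form $\Theta=dd^c\ell$ is smooth on $W$ and represents $2\pi E$. Since $E$ is exceptional over $X^+$ and $\phi_t$ is bounded, $\int_{Y^\circ}\Theta\wedge\omega_t^{n-1}=0$ for $t\geq0$. By Stokes' theorem,
$$\int_{k\le\ell\le2k}\sqrt{-1}\,\partial\ell\wedge\bar\partial\ell\wedge\omega_t^{n-1}=\int_k^{2k}dr\int_{\ell\le r}\Theta\wedge\omega_t^{n-1}=o(k).$$
Let $\xi_k=\xi(\ell/k)$, where $\xi$ is a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
$$\int\left(\ell\,|\Delta\xi_k|+|\nabla\xi_k|^2\right)\omega_t^n\to0, \tag{2.5}$$
boundedly in $t$. Since $R\ge-C$,
$$\frac d{dt}\int w_+\xi_k\,\omega_t^n\le\int w_+\Delta\xi_k\,\omega_t^n+C\int w_+\xi_k\,\omega_t^n.$$
Gronwall's inequality and (2.5) give $w_+=0$. ∎

## 3. Shrinking solitons and peak sections

### 3.1. Tangent flows

We use the theorem of Jian and Song [JS1] that
$$|R|\le C/|t|\qquad\text{for }t<0. \tag{3.1}$$
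In particular $|\dot u|\le C$ for $t<0$, and the volume forms at comparable negative times are comparable.

For $x\in X$, let $|t|^{-n}e^{-f_x}$ be a conjugate heat kernel based at $(x,0)$, that is, a limit of kernels based at $(x,t_i)$ with $t_i\uparrow0$. Under (3.1), the following hold uniformly in $x$ and $t<0$, at every scale [Pe, BZ, Ha].

- Balls of radius $r\le\sqrt{|t|}$ have volume at least $cr^{2n}$.
- The heat kernel between times $t'<t$ is at most $C(t-t')^{-n}$.
- We have $C^{-1}d_t(x,\cdot)^2/|t|-C\le f_x\le Cd_t(x,\cdot)^2/|t|+C$, and the mass of the kernel outside $B_t(x,r\sqrt{|t|})$ tends to $0$ as $r\to\infty$.
- The Nash entropy $\mathcal N_x(\tau)$ is bounded and monotone in $\tau$.

Call a sequence $(x_j,m_j)$ *almost self-similar* if $m_j\to\infty$ and $\mathcal N_{x_j}(\tau/m_j)-\mathcal N_{x_j}(1/m_j)\to0$ for each $\tau>0$. This is automatic when $x_j$ is constant and $m_j\to\infty$. A subscript $j$ will denote quantities at scale $m_j$.

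**Theorem 3.1** (Bamler [Ba1, Ba2]; see also [Ha, HJ]). *Along a subsequence of an almost self-similar sequence, there is a connected Kähler manifold $(M,\omega_M)$ with a function $f$ such that*
$$\mathrm{Ric}(\omega_M)+dd^cf=\omega_M,\qquad\nabla\nabla f=0,$$
*and the following hold.*

*(1) Let $\mathcal R=M\times(-\infty,0)$ be the associated Ricci flow spacetime. Its slice $M_t$ has metric $|t|\omega_M$, and its worldlines follow $\nabla f$ with parameter proportional to $-\log|t|$. There are time-preserving embeddings $\iota_j$ of an exhaustion of $\mathcal R$ into the rescaled flows, under which the metrics, complex structures, time vector fields and the functions $f_j=f_{x_j}$ converge smoothly. The total mass of $e^{-f_j}$ on each slice converges to that of $e^{-f}$.*

*(2) The sublevel sets of $f$ are relatively compact in the metric completion $\overline M$. In each of them, the points within distance $r$ of $\overline M\setminus M$ have volume $O(r^3)$.*

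Add the same constant to $f$ and to all $f_j$ so that $|\nabla f|^2=f+\Delta f$ on $M$. Then $v=|t|f$ satisfies $\Box v=0$ and $H=0$ on $\mathcal R$. The holomorphic field $V=\nabla^{1,0}v$ is constant along worldlines. By (3.1), $\Delta f$ is bounded on $M$.

Convergence of the mass and the upper bound for $f_j$ imply the following. For every $t<0$ and $r,\epsilon>0$, there is a compact set $Z\subset M_t$ such that
$$\mathrm{vol}_t\left(B_t(x_j,r)\setminus\iota_j(Z)\right)<\epsilon\qquad\text{for large }j. \tag{3.2}$$

**Lemma 3.2.** *For almost every $p\in M$, the orbit $e^{zV}p$ is defined in $M$ for all $z\in\mathbb C$.*

*Proof.* Fix a sublevel set of $f$ and a disc in $\mathbb C$ centered at $0$. Along orbits which start in this set, and for $z$ in this disc, $f$, $|V|$ and the logarithm of the Jacobian of $e^{zV}$ are bounded.

Suppose the orbit of $p$ is not defined on the whole disc, and let $r$ be small. Take the largest concentric disc on which the orbit is defined and stays at distance at least $r$ from $\overline M\setminus M$. The orbit extends to a $cr$-neighborhood of that disc. It comes within $2r$ of $\overline M\setminus M$ on a set of area at least $cr^2$. By Fubini's theorem, such points $p$ have measure at most $Cr^{-2}\cdot r^3$. Let $r\to0$. ∎

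### 3.2. Peak sections

From now on, scales $m$ are large integers such that $mL$ is a line bundle. For $s\in H^0(X,mL)=H^0(Y,mL)$, we put, at scale $m$,
$$|s|_t^2=|s|^2e^{-u_t},\qquad\|s\|^2=\int_X|s|_{-1}^2\,\omega_{-1}^n.$$

**Lemma 3.3.** *For $t\in[-1,0)$, we have $|s|_t^2+|\nabla s|_t^2\le C\|s\|^2$.*

*Proof.* Let $Q=|s|_t^2$ and $P=|\nabla s|_t^2$. From (2.3),
$$\Box Q=-P,\qquad \Box P\le-|\nabla\nabla s|^2-|\bar\nabla\nabla s|^2+2|dd^cu|\,P.$$
We have $\Box(t^2R)=2tR+|t\,\mathrm{Ric}|^2$. By (2.2) and (3.1), for suitable constants $A$ and $B$ the function $G=e^{A(t+2)}(B+t^2R)$ satisfies
$$1\le G\le C,\qquad\Box G\ge2|dd^cu|\,G\qquad\text{on }[-2,0).$$
Now
$$\Box\frac PG=\frac{\Box P}G-\frac{P\,\Box G}{G^2}-\frac{2P|\nabla G|^2}{G^3}+\frac{2\,\mathrm{Re}\langle\nabla P,\nabla G\rangle}{G^2}\le0,$$
because $|\nabla P|^2\le2P(|\nabla\nabla s|^2+|\bar\nabla\nabla s|^2)$. Thus $(t+2)P/G+Q$ is a subsolution of the heat equation. The heat kernel bound, applied from time $-2$, finishes the proof. ∎

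**Proposition 3.4.** *Let $(x_j,m_j)$ be almost self-similar. After passing to a subsequence and multiplying all $m_j$ by a fixed integer, there are sections $s_j\in H^0(m_jL)$ with $\|s_j\|\le C$ such that the functions $v_j=-\log|s_j|_t^2$ have the following properties.*

*(1) $v_j\to v$ smoothly on compact subsets of $\mathcal R$.*

*(2) For each $r$, $v_j(\cdot,-1)$ is bounded on $B_{-1}(x_j,r)$, uniformly for large $j$.*

*(3) For each $\Gamma$, there is $r$ such that $\{v_j(\cdot,-1)\le\Gamma\}\subset B_{-1}(x_j,r)$ for large $j$.*

*Proof.* Consider the metrics $e^{-u_j+|t|f_j}$ on $m_jL$. By (2.2), their curvatures and their logarithmic time derivatives tend smoothly to zero on $\mathcal R$. For a loop $\gamma$ in $M$, let $\gamma_t$ be its copy in $M_t$. Along a subsequence, the holonomies around $\gamma_t$ converge to a character $\mathrm{hol}(\gamma)$ of $\pi_1(M)$, independent of $t$.

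*Step 1.* Given $\epsilon>0$, Theorem 3.1(2) provides $\zeta\in C_c^\infty(M)$ with
$$\int_M\left((1-\zeta)^2+|\nabla\zeta|^2\right)e^{-f}<\epsilon,\qquad 0\le\zeta\le1.$$
Choose $k$ such that $\mathrm{hol}^k$ is very close to the trivial character on a compact domain containing the support of $\zeta$. Work at scale $km_j$ and time $-1$, which corresponds to the slice $M_{-1/k}$. On this domain, $km_jL$ has a section $e_j$ of unit length for the almost flat metric, with $|\nabla e_j|^2\le\epsilon$.

Write $km_jL=K_X+(km_jL-K_X)$. The weight $\phi_{-1}$ on the second summand has curvature $\omega_{-1}$, and $e^{-\phi_{-1}}$ is a constant multiple of $e^{-u_{-1}}\omega_{-1}^n$. Hörmander's estimate therefore corrects $\zeta e_j$ to a holomorphic section $s_j$ with
$$\limsup_j\int_X\left(|s_j|_{-1}-e^{-f_j/2}\right)^2\omega_{-1}^n\le C\epsilon, \tag{3.3}$$
where $C$ is independent of $k$ and $\epsilon$. By Lemma 3.3, $|s_j|_{-1}$ is uniformly Lipschitz. Since $f_j$ is bounded near $x_j$ and balls are noncollapsed, $|s_j|_{-1}(x_j)\ge c$ once $\epsilon$ is small. Fix such an $\epsilon$, and replace $m_j$ by $km_j$.

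*Step 2.* The character is now trivial. Indeed, $|\dot u|\le C$ and Lemma 3.3 show that $|\nabla s_j|_t/|s_j|_t\le C$ on $B_t(x_j,c)$, with constants independent of $t\in[-1,0)$. The loop $\gamma_t$ has length $O(\sqrt{|t|})$ and lies within $O(\sqrt{|t|})$ of $x_j$. So the holonomy of $e^{-u_j}$ around it is $1+O(\sqrt{|t|})$. The factor $e^{|t|f_j}$ contributes $O(|t|)$. Letting $t\to0$ gives $\mathrm{hol}(\gamma)=1$.

*Step 3.* Repeat Step 1 with $k=1$ and with $\epsilon$ tending slowly to zero. Then the integral in (3.3) tends to zero. Together with the Lipschitz bound, noncollapsing and the bounds for $f_j$, this gives (2) and (3).

Finally, $e^{-v_j+|t|f_j}$ subconverges smoothly on $\mathcal R$. The limit is locally the squared modulus of a holomorphic function, it is constant along worldlines, and it equals $1$ on $M_{-1}$. By the identity theorem on the connected slices, the set of times at which it is identically $1$ is open and closed. This proves (1). ∎

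**Corollary 3.5.** *There are $k_0,c,C$ with the following property. Let $m$ be a large multiple of $k_0$, let $s^0,\dots,s^N$ be an orthonormal basis of $H^0(mL)$, and let $\Phi:Y\to\mathbb P^N$ be the associated map. Then, at scale $m$,*
$$C^{-1}\le\sum|s^i|_t^2\le C,\qquad\mathrm{tr}_{\omega_t}\Phi^*\omega_{FS}\le C\qquad\text{for }-1\le t\le c. \tag{3.4}$$
*Consequently, for all small $t>0$, the original flow satisfies on $Y^\circ$*
$$0\le u_t-\phi_0\le Ct,\qquad\int_t^{3t}|R|\,dt'\le C. \tag{3.5}$$

*Proof.* We claim that there is $k_1$ such that, for every $x$ and every large $m$, some $k\le k_1$ admits a section $s\in H^0(kmL)$ with $\|s\|=1$ and $|s|_{-1}(x)\ge1/k_1$. Otherwise, choose $(x_j,m_j)$ with $m_j\ge j$ for which this fails with $k_1=j$. The Nash entropy is bounded and monotone, so there are integers $k_j\le\sqrt j$ such that $(x_j,k_jm_j)$ is almost self-similar. This contradicts Proposition 3.4(2).

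Taking the powers $s^{k_1!/k}$ and using (3.1) gives the lower bound in (3.4) for $t<0$. For the upper bounds, choose the basis so that at most $n+1$ elements have nonzero first jet at a given point, and apply Lemma 3.3.

The function $e=\mathrm{tr}_\omega\Phi^*\omega_{FS}$ satisfies $\Box e\le Ce^2$, with $C$ independent of $N$. It is bounded for each fixed $m$ by Lemma 2.3. Lemma 2.1 therefore extends the uniform bound for $e$ to $[0,c]$. Applying that lemma to the equation $\Box(-\log\sum|s^i|_t^2)=e$ completes (3.4).

Choosing $m$ comparable to $c/t$ gives $u_t-\phi_0\le Ct$. The rest of (3.5) follows from $\dot u=n+tR$ and $R\ge-C$. ∎

### 3.3. Cut-off functions

Given $x$ and $m$ as in Corollary 3.5, choose the basis so that only $s^0$ is nonzero at $x$, and put
$$\vartheta=|s^0|^2\Big/\sum|s^i|^2.$$
Let $\Omega_{m,x}\subset Y$ be the component of $\{\vartheta>1/4\}$ containing $\pi(x)$. We use the same symbol for its connected preimage in $X$. By (3.4),
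$$|\nabla\vartheta|^2+|\Delta\vartheta|\le C\qquad\text{for }-1\le t\le c.$$

Since $\|s^0\|=1$, the set $\{\vartheta>1/8\}$ has bounded volume for $t\in[-1,0)$. It contains the ball of radius $c\sqrt{|t|}$ about each point of $\Omega_{m,x}$. By noncollapsing and connectedness, $\Omega_{m,x}$ has diameter at most $C(t)$ for each $t\in[-1,0)$.

**Lemma 3.6.** *Let $x\in X$ and $m_j\to\infty$. Given $r,\Lambda,\epsilon>0$, there are smooth functions $\eta_j:Y\to[0,1]$ such that, at scale $m_j$ and for large $j$:*

*(1) $\eta_j=1$ on $B_{-1}(x,r)$;*

*(2) $|\nabla\eta_j|^2+|\Delta\eta_j|\le\epsilon$ for $|t|\le\Lambda$;*

*(3) for each $t\in[-\Lambda,0)$, the support of $\eta_j$ has diameter bounded independently of $j$.*

*Proof.* Take multiples $m_j'$ of $k_0$ with $m_j'/m_j\to\delta$, where $\delta>0$ is small. On $\Omega_{m_j',x}$, let $\eta_j$ be a fixed function of $\vartheta$ which is $0$ for $\vartheta\le1/2$ and $1$ for $\vartheta\ge3/4$. Extend it by zero and rescale the preceding estimates. ∎

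### 3.4. The potential at the singular time

For the rest of the paper, fix $x\in X$ and multiples $m_j\to\infty$ of $k_0$. Apply Proposition 3.4 with $x_j=x$. On $\{s_j\ne0\}$, set
$$\varphi_j=\phi_j-\log|s_j|^2,\qquad \rho_j=\varphi_j(\cdot,0)=v_j(\cdot,0).$$
At time $t$, $\varphi_j$ is a weight on $tK$. Note that $|\rho_j-v_j(\cdot,t)|\le C|t|$.

**Proposition 3.7.** *For every $\Gamma$ and $\epsilon>0$, and for all large $j$,*
$$|\nabla\rho_j|^2_{\omega_j(0)}\le\rho_j+\epsilon\qquad\text{on }Y^\circ\cap\{\rho_j\le\Gamma\}.$$

*Proof.* By Proposition 3.4(3) and Lemma 3.6, there are cut-off functions $\eta_j$ equal to $1$ on $\{\rho_j\le\Gamma\}$, with $|\Delta\eta_j|\le1$. Let $H_j$ be the quantity (2.4) for $v_j$. Proposition 3.4(2), Lemma 3.3 and (3.1) give $|H_j|\le A$ on the support of $\eta_j$ for $t\in[-1,0)$, with $A$ independent of $j$.

Extend $G_j=(H_j-A(1-\eta_j))_+$ by zero to $X$. Then $\Box G_j\le A$ weakly. For $0<\delta<1$ and $t\in[-\delta/2,0)$, we obtain
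$$G_j(\cdot,t)\le C\delta^{-n}\int_XG_j(\cdot,-\delta)\,\omega_j(-\delta)^n+A\delta.$$
The integral tends to zero as $j\to\infty$. Indeed, $H_j\to0$ on compact subsets of $M_{-\delta}$, and (3.2) applies to the support of $\eta_j$. Choose $\delta$ small, then $j$ large, and let $t\uparrow0$. ∎

## 4. Variation of Kähler potentials

### 4.1. Twisted Kähler–Einstein metrics

Let $B$ be a $\mathbb Q$-line bundle on $X^+$ such that $\mathcal A=B+K_{X^+}$ is ample. For a bounded psh weight $\chi$ on $B$, there is a unique bounded psh weight $\psi$ on $\mathcal A$ with
$$(dd^c\psi)^n=e^{\psi-\chi}. \tag{4.1}$$
It is continuous on $Y^\circ$ [EGZ1, D+].

By the comparison principle, $\chi\mapsto\psi$ is monotone and does not increase distances in the supremum norm. Moreover, suppose that a psh weight $\psi'$ on $\mathcal A$ is a locally bounded subsolution of (4.1) on a Zariski open set. Then $\psi'\le\psi$, as one sees by comparing $\max(\psi,\psi')$ with $\psi$.

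Let $D\subset\mathbb C$ be a disc. Call a family of bounded weights $\chi_z$, $z\in D$, *admissible* if it is jointly psh on $X^+\times D$, each $\chi_z$ is continuous on $Y^\circ$, and $z\mapsto\chi_z$ is continuous in the supremum norm. The following is essentially a special case of [CGP]. We give a proof using balanced metrics (cf. [Ts, BBGZ]).

**Proposition 4.1.** *If $\chi_z$ is admissible, then the family of solutions $\psi_z$ of (4.1) is admissible.*

*Proof.* Only joint plurisubharmonicity needs proof. Let $m=l!$ be large and put $c_n=(2\pi)^nn!$. For a psh weight $\alpha$ on $\mathcal A$, define
$$T_m\alpha=\frac1m\log\left(c_nm^{-n}\sum|\sigma_i|^2\right).$$
Here $\sigma_i$ is an orthonormal basis of the sections of $m\mathcal A$ that have finite norm $\int|\sigma|^2e^{-m\alpha}e^{\alpha-\chi}$.

The map $T_m$ is monotone, and $T_m(\alpha+c)=T_m\alpha+(1-1/m)c$. So it is a contraction on bounded psh weights, with a unique fixed point $\psi_m$.

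Write $K_W=K_{X^+}+E'$, where $E'\geq0$ is exceptional. Multiplication by $s_{E'}^m$ identifies the sum above with the Bergman kernel of $m(K_W+B)$ for the psh weight $(m-1)(\alpha+\log|s_{E'}|^2)+\chi$. By the positivity theorem of Berndtsson and Păun [BP], $T_m$ preserves jointly psh families. Iterating from a weight independent of $z$ shows that $\psi_{m,z}$ is jointly psh.

Fix $z$. The fixed point equation gives
$$\int e^{\psi_m-\chi}=c_nm^{-n}h^0(m\mathcal A)\longrightarrow(2\pi)^n\mathcal A^n=\int e^{\psi-\chi}. \tag{4.2}$$

For a lower bound, take a small rational $\delta>0$, so that $\mathcal A-\delta E$ is ample on $W$. The density $|s_E|^{2\delta}e^{-\chi}$ is bounded on $W$ and continuous off $E$. Approximate it from above, in $L^1$, by a smooth positive density $\mu$. By the Aubin–Yau theorem, there is a smooth weight $\alpha$ on $\mathcal A-\delta E$ with $(dd^c\alpha)^n=e^\alpha\mu$.

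Then $\psi'=\alpha+\delta\log|s_E|^2$ is a subsolution of (4.1), so $\psi'\le\psi$. For fixed $\delta$, this bounds $\alpha$ from above independently of $\mu$. Hence $\int e^{\psi'-\chi}$ can be made arbitrarily close to $\int e^{\psi-\chi}$, by choosing first $\delta$ and then $\mu$.

For a section $\sigma$ of $m(\mathcal A-\delta E)$, the squared norm of $\sigma s_E^{m\delta}$ defined by $\psi'$ is at most $\int|\sigma|^2e^{-m\alpha}(dd^c\alpha)^n$. Tian's asymptotic formula for the Bergman kernel [Ti] therefore gives $T_m\psi'\ge\psi'-o(1)/m$. Put $c=\sup(\psi'-\psi_m)$. Then
$$\psi_m=T_m\psi_m\ge\psi'-o(1)/m-(1-1/m)c,$$
and so $c\le o(1)$.

Together with (4.2), this shows that $\psi_m\to\psi$ in measure for every $z$. By (4.2), the $\psi_m$ are locally uniformly bounded above. So $\psi$ agrees almost everywhere with a jointly psh weight. It is continuous on $Y^\circ\times D$ and bounded, which proves the claim. ∎

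### 4.2. The limit flow

We now write $M$ for the slice $M_{-1}$, and use only the embeddings $\iota_j$ of this slice. Thus $\iota_j$ no longer depends on time.

**Proposition 4.2.** *Along a subsequence, there is a nonempty open set $M^\circ\subset M$, the complement of an analytic subset, with the following properties. Each compact subset of $M^\circ$ is mapped into $Y^\circ$ for large $j$. The pull-backs of $\omega_j$, $v_j$ and $\varphi_j$ converge smoothly on compact subsets of $M^\circ\times\mathbb R$, to limits $\omega_\infty$, $v$ and $\varphi$. Moreover $\ddot\varphi\le0$, and for $t<0$ we have $\nabla^{1,0}v=V$ and $H=0$.*

*Proof.* Consider $\Phi$ and $\Omega_j=\Omega_{m_j,x}$ at scale $m_j$. The map $\Phi$ is finite on $Y$, and it maps $\Omega_j$ properly to a ball of fixed radius centered at $\Phi(x)$. Since $\dim Y=n$, Lelong's inequality gives
$$\int_{\Omega_j}\Phi^*\omega_{FS}^n\ge c.$$
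By (3.2) and (3.4), there are points $p_j$ in the image of a fixed compact subset of $M$ at which $\Phi^*\omega_{FS}\ge c\,\omega_j(-1)$. So there are unit sections $s^1_j,\dots,s^n_j$ vanishing at $p_j$ whose derivatives there are uniformly independent.

The holomorphic maps
$$F_j=(s^1_j/s_j,\dots,s^n_j/s_j)$$
are uniformly bounded on each ball $B_{-1}(x,r)$. They subconverge to a holomorphic map $F:M\to\mathbb C^n$ of generic rank $n$. Let $M^\circ$ be the set where $dF$ is invertible. Near the image of a point of $M^\circ$, $F_j$ is a holomorphic chart of uniform size. Since $F_j$ factors through $Y$, this chart lies in $Y^\circ$.

Fix $\Lambda$, and take $\eta_j$ from Lemma 3.6. For a large constant $A$, the function
$$(t+\Lambda)\,\eta_j^2|\nabla F_j|^2+A|F_j|^2$$
is a subsolution of the heat equation on $\{\eta_j>0\}\times[-\Lambda,\Lambda]$. It is bounded for each $j$ by Lemma 2.3. Lemma 2.1 then bounds it uniformly.

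Thus $\omega_j(t)$ is bounded below in the chart $F_j$ for $|t|\le\Lambda-1$. Its volume form is bounded above, by (3.1) and Lemma 2.2. The local estimates of Sherman and Weinkove [SW] give bounds for all derivatives. As $\Lambda$ is arbitrary, the metrics subconverge for all $t\in\mathbb R$.

The convergence of $v_j$ and $\varphi_j$ follows from
$$\dot v_j=n+tR_j,\qquad\varphi_j=v_j+t\log\omega_j^n-nt.$$
Lemma 2.2 gives $\ddot\varphi\le0$ in the limit. By Lemma 3.2, the worldline of almost every $p\in M^\circ$ stays in $\mathcal R$ for all $t<0$. The last assertions hold along these worldlines, and hence everywhere by continuity. ∎

### 4.3. Dependence on the scale

**Proposition 4.3.** *For every $t>0$, the weight $\varphi_t^a$ defined by (1.2) is jointly psh on $M^\circ\times\mathbb C$.*

*Proof.* It suffices to treat a rational time $t_1>0$. Fix a compact set $Z\subset M^\circ$, a disc $D$ and $\epsilon\in(0,1)$. Choose an integer $A$ with $A^{-1}\le a\le A-1$ on $D$. For large $j$, we will construct a psh weight within $C\epsilon$ of $\varphi^a_{j,t_1}$ on $\iota_j(Z)\times D$, where $C=C(n,A,t_1)$. The proposition then follows by passing to the limit in the charts $F_j$.

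*Step 1: a psh family of initial data.* Take cut-off functions $\eta$ equal to $1$ on $\iota_j(Z)$, such that $|\nabla\eta|^2+|\Delta\eta|\le\epsilon$ for all the flows $\varphi_j^a$ and $0\le t\le t_1$. Choose $\Gamma$, independent of $j$, with $\rho_j+1\le\Gamma$ on the support of $\eta$.

Now fix a large $j$ and drop it from the notation. Put $\tilde\rho=\rho+\epsilon$. By Proposition 3.7, $|\nabla\tilde\rho|^2\le\tilde\rho$ on $\{\tilde\rho<A\Gamma+1\}$. This inequality says exactly that $e^{z+\bar z}\tilde\rho$ is jointly psh there. It also shows that $\tilde\rho\geq0$. Define
$$\chi_0=\max\left(a\tilde\rho,\;A\tilde\rho-A\Gamma\right).$$
This equals $a\tilde\rho$ on $\{\tilde\rho\le\Gamma\}$ and $A\tilde\rho-A\Gamma$ on $\{\tilde\rho>A\Gamma\}$. Hence $\psi_0=\chi_0+A\log|s|^2$ extends to an admissible family of weights on $AmL$ over $X^+$.

Let $h=t_1/N$. For $1\le k\le N$, define bounded psh weights $\psi_k$ on the ample bundles $AmL+khK_{X^+}$ by
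$$(dd^c\psi_k)^n=e^{(\psi_k-\psi_{k-1})/h}. \tag{4.3}$$
After dividing the weights by $h$ and adding constants, this is (4.1). By Proposition 4.1, every $\psi_k$ is admissible. We compare $\chi_k=\psi_k-A\log|s|^2$ with $\varphi^a_{kh}$.

*Step 2: the lower bound.* For small $\delta>0$, put
$$\bar\varphi_t=\frac1{2\delta}\int_{1-\delta}^{1+\delta}\varphi^a_{\tau t}\,d\tau.$$
Then $\bar\varphi_0=a\rho\le\chi_0$. Since $A>a$, the weight $\bar\varphi_t+A\log|s|^2$ is psh on $AmL+tK_{X^+}$.

Apply concavity of $\log\det$ to the forms $\tau^{-1}dd^c\varphi^a_{\tau t}$ and the probability measure $\tau\,d\tau/2\delta$. This gives
$$\log(dd^c\bar\varphi_t)^n\ge\partial_t\bar\varphi_t-C\delta^2.$$
By (3.5), $|\partial_t^2\bar\varphi_t|\le C/(\delta t)$. Taylor's formula with integral remainder then yields, also for $k=1$,
$$\log(dd^c\bar\varphi_{kh})^n\ge\frac{\bar\varphi_{kh}-\bar\varphi_{(k-1)h}}h-C\delta^2-\frac C{\delta k}.$$
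Using the comparison principle for (4.3) inductively, we obtain
$$\chi_N\ge\bar\varphi_{t_1}-Ct_1\delta^2-\frac{Ch(1+\log N)}\delta.$$
Choose $\delta$ small and then $N$ large. It follows that $\chi_N\ge\varphi^a_{t_1}-\epsilon$ on $\iota_j(Z)\times D$.

*Step 3: the upper bound.* On $\Omega=\{\eta>0\}\cap Y^\circ$, put
$$\beta=C_1\epsilon-2n\log\eta+\epsilon'\ell,\qquad C_1=(2n+1)(1+t_1).$$
This function tends to $+\infty$ at the boundary of $\Omega$. By Lemma 2.3, $\Delta\ell$ is bounded above. So for small $\epsilon'>0$ we have $\Delta\beta\le(2n+1)\epsilon/\eta^2$ along all the flows $\varphi^a$. Therefore
$$n\log\left(1+\frac{1+t_1}n(\Delta\beta)_+\right)\le\beta. \tag{4.4}$$
Let $C_2$ be an upper bound for $\ddot\varphi^a$, and define
$$U_k=\varphi^a_{kh}+(1+kh)\beta+A\epsilon+C_2kh^2.$$
We claim that $\chi_k\le U_k$ on $\Omega$. This holds for $k=0$, because $\chi_0=a\tilde\rho$ there.

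Suppose it holds for $k-1$ and fails for $k$. The difference $\chi_k-\varphi^a_{kh}$ is bounded on $\Omega$, so $\chi_k-U_k$ has a positive interior maximum. By (4.3) and the induction hypothesis,
$$(dd^c\chi_k)^n\ge e^{(\chi_k-U_{k-1})/h}.$$
A locally bounded psh subsolution of this equation is a viscosity subsolution [EGZ2]. Hence, at the maximum point, $dd^cU_k\ge0$ and
$$\log(dd^cU_k)^n>\frac{U_k-U_{k-1}}h\ge\dot\varphi^a_{kh}+\beta.$$
On the other hand, the arithmetic–geometric mean inequality and (4.4) give $\log(dd^cU_k)^n\le\dot\varphi^a_{kh}+\beta$. This contradiction proves the claim.

Letting $\epsilon'\to0$ and taking $N$ large, we get $\chi_N\le\varphi^a_{t_1}+C\epsilon$ on $\iota_j(Z)\times D$. Thus $\chi_N$ is the required psh weight. ∎

## 5. Expanding solitons

### 5.1. The general case

We can now prove the main theorem.

**Theorem 5.1.** *Let $\omega(t)$ be a Kähler–Ricci flow on a projective manifold $X$, with rational initial class and with a volume noncollapsing first singularity at $t=0$. Continue it on $X^+$ as in Section 2.1. Let $x\in X$, let $\lambda_j\to\infty$, and put $\omega_j(t)=\lambda_j\omega(t/\lambda_j)$.*

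*After passing to a subsequence, let $M$ be the regular part of the tangent shrinking soliton at $x$. There are a dense open set $M^\circ\subset M$ with analytic complement, and time-independent open embeddings $\iota_j$ of an exhaustion of $M^\circ$ into $Y^\circ$, such that:*

*(1) The complex structures and the flows $\iota_j^*\omega_j(t)$ converge smoothly on compact subsets of $M^\circ\times\mathbb R$ to a Kähler–Ricci flow $\omega_\infty(t)$.*

*(2) There are a smooth function $v$ on $M^\circ\times\mathbb R$ and a holomorphic vector field $V$ on $M^\circ$ such that, for every $t\in\mathbb R$,*
$$\omega_\infty+t\,\mathrm{Ric}(\omega_\infty)=dd^cv,\qquad\nabla^{1,0}v=V.$$
*Thus $\omega_\infty(t)$ is a gradient shrinking soliton for $t<0$, a Kähler cone metric for $t=0$, and a gradient expanding soliton for $t>0$.*

*(3) No volume is lost. Given $p\in M^\circ$, $t\in\mathbb R$ and $r,\epsilon>0$, there is a compact set $Z\subset M^\circ$ such that, for large $j$, the ball of radius $r$ about $\iota_j(p)$ in $(Y^\circ,\omega_j(t))$ has volume less than $\epsilon$ outside $\iota_j(Z)$.*

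*Proof.* The statement is unchanged if we multiply $\lambda_j$ by a sequence converging to a positive number. So we may assume that $\lambda_j=m_j$ is as in Section 3.4. Then (1) is Proposition 4.2, and the first equation in (2) is the limit of (2.2).

The Lie derivative of the weight $\varphi_t$ along $V$ is, in local coordinates,
$$\mathcal L_V\varphi=V^i\varphi_i+t\,\partial_iV^i.$$
For $t<0$, Proposition 4.2 and the identity $\varphi=v+t\log\omega_\infty^n-nt$ give
$$\mathcal L_V\varphi=|\nabla v|^2+t\Delta v=v. \tag{5.1}$$
For all $t$, differentiation of (1.2) gives
$$\partial_z\varphi^a_t=a\,v_{t/a}. \tag{5.2}$$

Let $p\in M^\circ$ have a complete complex orbit, as in Lemma 3.2. The set $S$ of those $z$ for which $e^{-zV}p\notin M^\circ$ is a proper analytic subset of $\mathbb C$, hence closed and discrete. Fix a frame of $K$ at $p$, and define on $\mathbb C\setminus S$
$$\Psi_t(z)=\left((e^{-zV})^*\varphi_t^{a(z)}\right)(p).$$
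By (5.1) and (5.2), $\Psi_t$ is independent of $z$ when $t<0$.

Let $t>0$. By Proposition 4.3, $\Psi_t$ is subharmonic: the change of frame only adds $t\log|\det D e^{-zV}(p)|^2$, which is harmonic in $z$. Since $\ddot\varphi\le0$,
$$\Psi_t(z)\le\Psi_{-1}(z)+(t+1)\,\dot\Psi_{-1}(z),$$
and the right side is independent of $z$. So $\Psi_t$ extends across $S$ to a subharmonic function on $\mathbb C$ which is bounded above. It is therefore constant.

Differentiating at $z=0$ gives $\mathcal L_V\varphi=v$ at $(p,t)$. This holds for almost every $p$, and by continuity on all of $M^\circ\times\mathbb R$. Applying $\partial_{\bar j}$, we get $V^ig_{i\bar j}=v_{\bar j}$, which is the second equation in (2). At $t=0$, the two equations say that the real Hessian of $v$ is a positive constant multiple of the metric. This is the cone equation.

For (3), apply Lemma 3.6 with a small gradient bound. The ball in question lies in $\{\eta_j>0\}$, hence in a fixed ball $B_{-1}(x,r')$. By Lemma 2.2 and (3.1), $\omega_j(t)^n\le C(t)\,\omega_j(-1)^n$. Now use (3.2) and the fact that $M\setminus M^\circ$ has measure zero. ∎

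### 5.2. Smooth canonical models

If $X^+$ is smooth, the continued flow is smooth on $X^+$ for $t>0$ [ST].

**Theorem 5.2.** *In Theorem 5.1, assume that $X^+$ is smooth. Then $|R|\le C/t$ for small $t>0$. For each $t>0$ and $p\in M^\circ$, the spaces $(X^+,\omega_j(t),\iota_j(p))$ subconverge in the pointed Gromov–Hausdorff sense to a complete space with singularities of codimension at least four. Its regular part is a gradient expanding Kähler–Ricci soliton containing $(M^\circ,\omega_\infty(t))$ as a dense open subset.*

*Proof.* For the curvature bound, work at scale $m$ over any of the sets $\Omega_{m,x'}$. By (3.4), $v=u-\log|s^0|^2$ is bounded there for $t\in[0,c]$. Let $\eta$ and $\eta'$ be cut-off functions of $\vartheta$, with $\eta=1$ on the support of $\eta'$ and $\eta'=1$ at $\pi(x')$.

The maximum principle for $(t-c/4)\eta^2|\nabla v|^2+Av^2$ bounds $|\nabla v|$ on the support of $\eta'$ for $t\ge c/2$. There, by (2.3), the function $Q=t\Delta v+2|\nabla v|^2$ satisfies
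$$\Box Q\le-|\nabla\bar\nabla v|^2\le C-Q^2/C.$$
The maximum principle for $(t-c/2)\eta'^2Q$ now bounds $tR=\Delta v-n$ over $\pi(x')$ for $t\in[3c/4,c]$. Since $m$ and $x'$ are arbitrary, $R\le C/t$. The lower bound is Lemma 2.2.

Next we show that Perelman's functional $\mathcal W(\omega_t,w,\tau)$ is uniformly bounded below for small $t>0$ and $\tau\le1$. Evolve a smooth positive probability density $w$ backwards from time $t$ by the conjugate heat equation. It stays bounded because $R\ge-C$. As time decreases to $0$, it converges locally smoothly on $Y^\circ$ to a function $w_0$. The volume forms are dominated by $C\omega_0^n$, so $w_0$ has mass one. Monotonicity and Fatou's lemma give
$$\mathcal W(\omega_t,w,\tau)\ge\mathcal W(\omega_0,w_0,\tau+t).$$
By (2.5), we can approximate the right side using the normalized densities $\xi_k^2w_0$, which have compact support in $Y^\circ$. For such a density the functional is continuous across $t=0$. It is therefore bounded below by Perelman's estimate on $X$.

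Bamler's compactness theorem for flows with bounded scalar curvature and entropy [Ba1] now gives the Gromov–Hausdorff limit, with smooth convergence on its regular part. Noncollapsing and Theorem 5.1(3) show that $M^\circ$ is dense in it.

As in the proof of Theorem 5.1(3), balls of bounded radius lie over sets on which $\rho_j$ is bounded. By (3.5), the functions $v_j$ are bounded on them as well. So they subconverge smoothly on the whole regular part, and the soliton equations extend to it by continuity. ∎

## 6. Further directions

### 6.1. The completion of the expander

When $X^+$ is singular, Theorem 5.1 accounts for all of the volume, but it does not exclude thin regions which affect distances. A noncollapsing estimate on $X^+$ at scale $\sqrt t$ would remove them. One would then like to identify the completion of $(M^\circ,\omega_\infty(1))$ with a quasi-projective variety, as predicted in [JST], and to compare it with the canonical model of the cone. We have not proved these statements.

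### 6.2. Later singular times

Smoothness of $X$ enters through (3.1) and the analysis of Section 3, while the forward argument already takes place on a singular variety. It is natural to expect that extending the results quoted in Section 3.1 to log terminal varieties would give (1.1) at every birational surgery of the flow.
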